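\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,dsfont,enumitem,titlesec,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{hyp}{Assumption}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathds{1}}
\newcommand{\Vpp}{V^{\mathrm{pp}}}
\newcommand{\ws}{w^{\mathrm{s}}}
\newcommand{\wl}{w^{\mathrm{l}}}
\newcommand{\Ds}{D^{\mathrm{s}}}
\newcommand{\Dl}{D^{\mathrm{l}}}
\newcommand{\Rat}{R_{\mathrm{at}}}
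\newcommand{\ndef}{\nu^{\mathrm{def}}}
\newcommand{\ndip}{\nu^{\mathrm{dip}}}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{Tr}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{.5em}{}[.]

\title{A Mott gap for the many-body Schr\"odinger model\\ of graphene at dissociation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the many-electron Schr\"odinger operator, in the continuum and without mean-field approximation, for nuclei of charge one at mutual distances at least $L$. We show that the neutral system is a Mott insulator when $L$ is large. Its charge gap is at least $I-A-o(1)$, where $I$ and $A$ are the ionization energy and the electron affinity of one atom, and this value is optimal for hydrogen. When the nuclei lie in a plane, as in graphene, the result holds for arbitrarily many nuclei if the Coulomb interaction is screened at any distance up to $e^{\epsilon L}$, and for up to $e^{\epsilon L}$ nuclei if it is not screened at all. We also prove that the one-body density matrix of every ground state decays faster than any power. In this range the exact theory has no Dirac cone at the Fermi level, in contrast with reduced Hartree-Fock theory.
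\end{abstract}

\tableofcontents

\section{Introduction}

In this article, we ask whether a crystal of widely separated atoms, each bringing one electron, has charged excitations of low energy. The electrons have spin $1/2$ and are described by the full many-body Schr\"odinger operator. The example we have in mind is graphene in the \emph{dissociation regime}, where the nuclei sit on a honeycomb lattice whose length scale $L$ is large.

For independent electrons on this lattice, the two lowest Bloch bands meet in Dirac cones \cite{Wallace,FW,FLW}. In order to take the interaction into account, Cazalis \cite{Cazalis} considered the periodic reduced Hartree-Fock (rHF) model. Under an ionization condition and a non-degeneracy condition, he proved that for large $L$ the mean-field operator has Dirac cones and that the Fermi level passes through their vertices. In that theory the crystal is a semi-metal, and the energies needed to add and to remove an electron differ only by their sign. It is left open in \cite{Cazalis} what happens beyond this approximation, for instance with the exchange term, which is known to deform the cones in an effective model \cite{HLS}.

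A very different answer was predicted by Mott in 1949 \cite{Mott}. In a dilute lattice of hydrogen atoms, a current can only be carried by pairs of ions $\mathrm{H}^+$ and $\mathrm{H}^-$. Creating such a pair costs the ionization energy $I$ minus the electron affinity $A$, while the kinetic energy gained by the ions is very small. The crystal should then be an insulator with gap close to $I-A$, whatever band theory says. This is the original example of a \emph{Mott insulator}, see also \cite{Kohn}.

The goal of this article is to prove Mott's prediction for the Schr\"odinger operator, with bounds that do not depend on the size of the crystal. For a planar crystal we treat two situations. In the first one, the number $M$ of nuclei is arbitrary and the Coulomb interaction is screened, at a distance which may be as large as $e^{\epsilon L}$. In the second one, there is no screening and $M\le e^{\epsilon L}$. We also treat screened three-dimensional crystals of any size. We do not treat the infinite sheet without screening, see Remark~\ref{rem:limits}.

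For a fixed number of nuclei, the limit $L\to\infty$ is classical \cite{MS,AS,Ana}, but these results require $L$ to be large depending on $M$. This is not a technical point. The gap is a difference of order one between energies of order $M$, which cannot be computed up to an error $o(1)$. A large neutral crystal also contains a positive density of short-lived pairs of ions, among which a single additional electron is not easy to locate. Finally, the isolated atoms have $2^M$ ground states because of spin, so that the stability theory of gapped phases \cite{BHM,MZ} does not apply.

Rigorous work on the Mott phase has mostly concerned the Hubbard model. Let us mention the one-dimensional solution of Lieb and Wu \cite{LW}, the strong coupling expansions of \cite{DFF} and the recent thermodynamic estimates of \cite{Miyao}. At weak coupling, Giuliani and Mastropietro \cite{GM} proved that the Dirac cones of the honeycomb Hubbard model persist. To our knowledge, no Mott gap uniform in the volume has been established for electrons in the continuum. Our proof does not go through a lattice model and does not use any information on the magnetic order.

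\subsection*{Organization of the paper}
The results are stated in Section~\ref{sec:results}. Theorem~\ref{theo:gap} gives the Mott gap, Theorem~\ref{theo:decay} gives the decay of the one-body density matrix, and Corollary~\ref{cor:honeycomb} concerns the honeycomb lattice. The two theorems are proved in Sections~\ref{sec:proof1} and~\ref{sec:proof2}. Appendix~\ref{sec:atom} contains elementary facts about one atom.

\section{Statement of the main results}\label{sec:results}

\subsection{The many-body model}
The electrons move in $\R^d$ with $d\in\{2,3\}$. All charges interact through
\[
w_m(y)\coloneqq\frac{e^{-m|y|}}{|y|}\,,\qquad m\ge0\,.
\]
The screening length is $1/m$, and $m=0$ is the Coulomb interaction. We fix a real and compactly supported pseudo-potential $\Vpp\in L^{p_0}(\R^d)$ with $p_0>d/2$, which may be zero. The case $d=2$, $m=0$ corresponds to the particles considered in \cite{Cazalis}.

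Let $X\subset\R^d$ be a finite set of $M\ge1$ nuclei. The Hamiltonian of $N\ge0$ electrons is
\[
\boxed{H_N\coloneqq\sum_{i=1}^N\Big(-\Delta_{y_i}+\sum_{x\in X}(\Vpp-w_m)(y_i-x)\Big)+\sum_{i<j}w_m(y_i-y_j)+\frac12\sum_{x\ne x'}w_m(x-x')\,.}
\]
It acts on $\bigwedge^NL^2(\R^d,\C^2)$ and is defined by its quadratic form on the antisymmetric functions of $H^1$. We denote by $E(N)$ the bottom of its spectrum. The system is neutral when $N=M$, and its \emph{charge gap} is
\[
\Delta(X)\coloneqq E(M+1)+E(M-1)-2E(M)\,.
\]

\subsection{The isolated atom}
Let $e_n$ be the value of $E(n)$ when $X=\{0\}$, so that $e_0=0$. We set
\[
I\coloneqq-e_1\,,\qquad A_1\coloneqq e_1-e_2\,,\qquad A\coloneqq\sup_{n\ge2}\frac{e_1-e_n}{n-1}\,.
\]
These numbers depend on $m$. We have $A=A_1$ as soon as $n\mapsto e_n$ is convex. The operator $h_m\coloneqq-\Delta+\Vpp-w_m$ has a negative eigenvalue for $m=0$, because of the Coulomb tail. Throughout the article we take
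\[
0\le m\le m_0\coloneqq\tfrac12\,|\inf\sigma(h_0)|\,.
\]
By Lemma~\ref{lem:atom} in the appendix, $A\ge0$ and $I-A$ is bounded from below by a positive constant on this interval. No condition on the atom is needed for this.

\subsection{The Mott gap}
Our only assumption depends on a small parameter $\epsilon>0$.

\begin{hyp}[Dissociation]\label{hyp}
There is $L\ge1/\epsilon$ such that $|x-x'|\ge L$ for all $x\neq x'$ in $X$, and such that one of the following conditions holds:
\begin{enumerate}[noitemsep,label=(\roman*)]
\item $X$ is contained in a plane and $\min(1/m,\,M)\le e^{\epsilon L}$;
\item $\min\big(1/(mL),\,M^{1/3}\big)\le\epsilon L$.
\end{enumerate}
\end{hyp}

No periodicity is required. For a fixed $m>0$, both conditions on the minimum hold for $L$ large, whatever the value of $M$. We can now state our main result.

\begin{theo}[Mott gap]\label{theo:gap}
For every $\eta>0$ there exists $\epsilon>0$, depending only on $\eta$, $d$ and $\Vpp$, such that under Assumption~\ref{hyp} we have
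\begin{equation}\label{eq:lower}
\boxed{E(N)-E(M)\ \ge\ \begin{cases}(I-\eta)(M-N)&\text{for all }N<M\,,\\ -(A+\eta)(N-M)&\text{for all }N>M\,.\end{cases}}
\end{equation}
In addition,
\begin{equation}\label{eq:upper}
E(M-1)-E(M)\le I+\eta\qquad\text{and}\qquad E(M+1)-E(M)\le-A_1+\eta\,.
\end{equation}
In particular, $I-A-2\eta\le\Delta(X)\le I-A_1+2\eta$.
\end{theo}

\begin{rem}[Hydrogen]
Take $d=3$, $m=0$ and $\Vpp=0$. A proton cannot bind three or more electrons \cite{Lieb}, hence $e_n=e_2$ for $n\ge2$ and $A=A_1$. The gap then converges to Mott's value $I-A$, which is about $12.8$ eV. The convergence is uniform over all planar configurations with $\log M=o(L)$.
\end{rem}

Since $E(M)<E(M-1)$ for small $\eta$, the HVZ theorem \cite{RS4,Lewin} shows that $H_M$ has a ground state $\Psi$. Its one-body density matrix is defined by $\langle f',\gamma_\Psi f\rangle=\langle a(f)\Psi,a(f')\Psi\rangle$, where $a(f)$ is the usual annihilation operator.

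\begin{theo}[Decay of the density matrix]\label{theo:decay}
There exist $\epsilon,\kappa,c,C>0$, depending only on $d$ and $\Vpp$, such that the following holds under Assumption~\ref{hyp}. For every normalized ground state $\Psi$ of $H_M$ and all balls $B,B'$ of radius $L$ at distance $r\ge10L$, we have
\[
\boxed{\|\one_B\,\gamma_\Psi\,\one_{B'}\|\le C\exp\big(-cL\,(r/L)^{\kappa}\big)\,.}
\]
\end{theo}

By comparison, the Fermi projector of a Dirac semi-metal is a discontinuous function of the quasi-momentum, so that its kernel is not even summable.

\subsection{The honeycomb lattice case}
The next statement follows at once from~\eqref{eq:lower}.

\begin{cor}[No Dirac cone at dissociation]\label{cor:honeycomb}
Let $\eta>0$ be small, let $\epsilon$ be given by Theorem~\ref{theo:gap}, and let $X$ be any finite subset of a honeycomb lattice with nearest neighbor distance $L\ge1/\epsilon$. Assume either that $m\ge e^{-\epsilon L}$, or that $M\le e^{\epsilon L}$. Then, for every $\mu\in(-I+\eta,-A-\eta)$, the function $N\mapsto E(N)-\mu N$ attains its minimum at $N=M$ only. Moreover, the addition energies $\sigma(H_{M+1})-E(M)$ and the removal energies $E(M)-\sigma(H_{M-1})$ do not meet this interval.
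\end{cor}

For $m\ge e^{-\epsilon L}$ one can let $M\to\infty$ at fixed $L$. The density is then exactly one electron per site on a whole interval of chemical potentials, and the one-particle spectral function vanishes on that interval. The Dirac cones of the mean-field theory cannot be seen in either quantity.

\begin{rem}[What is not proved]\label{rem:limits}
For $m=0$ we cannot let $M\to\infty$ at fixed $L$. We do not expect Theorem~\ref{theo:gap} to hold in that limit for arbitrary $X$ and $\Vpp$. Heuristically, a sheet of atoms carrying aligned dipoles creates potential differences proportional to $\log M$, which eventually exceed $I-A$. To rule this out on the honeycomb lattice seems to require information on the magnetic ground state. Also, our $\epsilon$ is very small. The results say nothing about the physical lattice constant, at which graphene is observed to be a semi-metal.
\end{rem}

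\section{Proof of Theorem~\ref{theo:gap}}\label{sec:proof1}

\subsection{Strategy of proof}
We may assume that $2\eta<\inf_m(I-A)$. We fix $\mu\in[-I+\eta,-A-\eta]$. Then
\begin{equation}\label{eq:mu}
-\mu\ge\eta\qquad\text{and}\qquad e_n-e_1-\mu(n-1)\ge\eta\,|n-1|\quad\text{for all }n\ge0\,.
\end{equation}
We introduce
\[
\cE\coloneqq\inf_{N\ge0}\big(E(N)-\mu N\big)\qquad\text{and}\qquad\cH\coloneqq H_N-\mu N-\cE\ge0\,.
\]
The infimum is finite by the Pauli principle. Indeed, $w_m\ge0$ and the one-body part of $H_N$ has finitely many eigenvalues below $\mu<0$. We are going to prove that $\cH\ge\eta/16$ whenever $N\ne M$, without ever estimating $\cE$.

Let $\cU\subset\R^{dN}$ be a set of configurations $\by=(y_1,\dots,y_N)$ which is symmetric, that is, invariant under permutations. We say that $\cU$ \emph{costs at least $c$} if
\[
\langle\phi,\cH\phi\rangle\ge c\,\|\phi\|^2
\]
for all antisymmetric $\phi\in H^1$ which vanish almost everywhere outside $\cU$. The proof has two parts.

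First, we show in Proposition~\ref{prop:defect} that a wrong charge in one given cell has a positive cost. One would like to replace the content of the cell by a neutral atom. This may raise the energy, since the electrostatic potential of the other charges can be very large. We repair instead a defect chosen at random in a large neighborhood, in such a way that the average electrostatic gain is a non-negative quadratic form, up to small errors.

Second, we must pass from one cell to the whole crystal. The union of $n$ sets of positive cost has a positive cost if each of them holds with a margin $b$ in $\R^{dN}$, the loss being of order $(b^{-1}\log n)^2$. For defects in single cells we only have $b\simeq L$, which cannot accommodate $n\to\infty$. We therefore erase small neutral clusters of charges, scale after scale. A charge that survives up to a large scale does so with a large margin, and the losses are summable. If $N\neq M$, some charge survives at all scales.

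Several ingredients are borrowed. We use the IMS formula \cite{CFKS}, and the partition of unity with logarithmic cost is of the kind used in \cite{LSST}. The positivity argument goes back to Onsager \cite{Onsager}. Multiscale decompositions into neutral clusters appear in the work of Fr\"ohlich and Spencer \cite{FS}, and the erasure rule of Section~\ref{sec:clusters} is a version of the renormalization group decoder of Bravyi and Haah \cite{BH}. What is new is their combination with the notion of cost.

\subsection{Notation}
The constants $C$ may depend on $\eta$, $d$ and $\Vpp$, but not on $\epsilon$, $L$, $m$, $X$, $N$ or $\mu$. We take $\epsilon$ small enough at several places. In particular $L\ge\max(1,16\Rat)$, where $\Rat$ is given by Lemma~\ref{lem:atom}. Spin variables are implicit, and the case $N=0$ is included, with $\R^{dN}$ reduced to a point. The quadratic form of $\cH$ is extended by the same formula to functions of $H^1$ with no symmetry.

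We write $w=w_m$ and $D(\sigma,\sigma')=\iint w(y-y')\diff\sigma(y)\diff\sigma'(y')$. The charge of a configuration is described by
\[
\nu\coloneqq\sum_{i}\delta_{y_i}-\sum_{x\in X}\delta_x\qquad\text{and}\qquad|\nu|\coloneqq\sum_{i}\delta_{y_i}+\sum_{x\in X}\delta_x\,.
\]
For $x\in X$ and $S\subset\{1,\dots,N\}$, we put $\nu_{x,S}\coloneqq\sum_{i\in S}\delta_{y_i}-\delta_x$. We denote by $H^{\mathrm{at}}_{x,S}$ the Hamiltonian of the electrons in $S$ with the single nucleus $x$.

Let $\Pi:\R^d\to\R^d$ be the map which collapses each ball $B(x,L/3)$ to its center $x\in X$. Precisely,
\[
\Pi(y)\coloneqq x+3\big(|y-x|-L/3\big)_+\frac{y-x}{|y-x|}\quad\text{if }|y-x|\le L/2\text{ for some }x\in X\,,
\]
and $\Pi(y)\coloneqq y$ otherwise. It is $3$-Lipschitz and $|\Pi(y)-y|\le L/3$. For $z\in\Z^d$ we define the cell $Q_z\coloneqq\Pi^{-1}\big(Lz+[0,L)^d\big)$ and its charge
\[
\boxed{q[\by](z)\coloneqq\nu(Q_z)\in\Z\,.}
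\]
The cells form a partition of $\R^d$, hence $\sum_zq[\by](z)=N-M$.

\subsection{Two localization lemmas}

\begin{lemma}\label{lem:IMS}
Let $G_1,\dots,G_n$ be real bounded Lipschitz functions on $\R^{dN}$, let $Z=\sum_jG_j^2$ and let $Z_0>0$. Assume that $\phi\in H^1$ vanishes outside $\{Z\ge Z_0\}$ and put $\tilde\phi=\max(Z,Z_0)^{-1/2}\phi$. Then
\[
\langle\phi,\cH\phi\rangle\ge\sum_j\langle G_j\tilde\phi,\cH G_j\tilde\phi\rangle-\int\sum_j|\nabla G_j|^2\,|\tilde\phi|^2\,.
\]
\end{lemma}
\begin{proof}
The Lipschitz functions $F_j=\max(Z,Z_0)^{-1/2}G_j$ satisfy $\sum_jF_j^2=1$ on $\{Z\ge Z_0\}$. Almost everywhere on this set, $\sum_j|\nabla F_j|^2\le Z^{-1}\sum_j|\nabla G_j|^2$. The result follows from the IMS formula
\[
\sum_j\langle F_j\phi,\cH F_j\phi\rangle=\langle\phi,\cH\phi\rangle+\int\sum_j|\nabla F_j|^2|\phi|^2\,.\qedhere
\]
\end{proof}

\begin{lemma}[Cost of a union]\label{lem:union}
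For $j=1,\dots,n$, let $\cB_j\subset\cU_j$ be symmetric sets such that $\cU_j$ costs at least $c$ and $\dist(\cB_j,\cU_j^c)\ge b>0$ for the Euclidean distance of $\R^{dN}$. Then $\bigcup_j\cB_j$ costs at least
\[
c-3\,b^{-2}(1+\log n)^2\,.
\]
\end{lemma}
\begin{proof}
Let $f_j=(1-b^{-1}\dist(\cdot,\cB_j))_+$, $p=1+\log n$ and $G_j=f_j^{\,p}$. These functions are symmetric and $G_j$ vanishes outside $\cU_j$. On $\bigcup_j\cB_j$ we have $Z=\sum_jf_j^{2p}\ge1$, and H\"older's inequality gives
\[
\sum_j|\nabla G_j|^2\le\frac{p^2}{b^2}\sum_jf_j^{2p-2}\le\frac{p^2}{b^2}\,n^{1/p}Z^{1-1/p}\le\frac{3p^2}{b^2}\,Z\,.
\]
We conclude by Lemma~\ref{lem:IMS} with $Z_0=1$.
\end{proof}

\subsection{Splitting of the interaction}
If the minimum in Assumption~\ref{hyp} is attained by the term containing $m$, we set $R\coloneqq\max(L,1/m)$. Otherwise we set $R\coloneqq\infty$. In both cases $R\ge L$ and $m\ge1/R$. The errors will be measured with
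\[
K(y)\coloneqq\frac{L\,e^{-|y|/(2R)}}{(L+|y|)^2}\qquad\text{and}\qquad\Lambda\coloneqq\sup_{y\in\R^d}\sum_{x\in X}K(y-x)\,e^{|y-x|/(4R)}\ \ge\ \frac1L\,.
\]
Notice that $K$ changes by a bounded factor when its argument is shifted by at most $L$.

Given a center $y_*\in\R^d$, we use the slowly varying weight
\[
g(y)\coloneqq\exp\Big(-\frac{L\,|\Pi(y)-y_*|}{12R^2}\Big)\,,
\]
so that $g\equiv1$ when $R=\infty$. It is constant on each ball $B(x,L/3)$ and satisfies
\begin{equation}\label{eq:g}
|\log g(y)-\log g(y')|\le\frac{L\,|y-y'|}{4R^2}\le\frac{|y-y'|}{4R}\,.
\end{equation}
From now on, $p\coloneqq1+\log\big(1+\sum_{x\in X}g(x)\big)$.

\begin{lemma}\label{lem:small}
We have $\Lambda\le C\epsilon$ and $p/L\le C\epsilon$, uniformly in $y_*$.
\end{lemma}
\begin{proof}
A ball of radius $t$ contains at most $\min(M,C(1+t/L)^{d'})$ nuclei, with $d'=2$ in case (i) of Assumption~\ref{hyp} and $d'=3$ in case (ii). We sum over dyadic shells. In case (i), we find $L\Lambda\le C\log(2R/L)$ if $R<\infty$ and $L\Lambda\le C\log(2M)$ if $R=\infty$. In case (ii), we find $L\Lambda\le CR/L$ and $L\Lambda\le CM^{1/3}$ respectively. Likewise, $\sum_xg(x)\le C(R/L)^6$ if $R<\infty$, and $\sum_xg(x)=M$ otherwise. Both claims now follow from Assumption~\ref{hyp}.
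\end{proof}

With $m'=\max(m,1/L)$, we split $w=\ws+\wl$ where
\[
\ws\coloneqq w_{m'}\qquad\text{and}\qquad\wl(y)\coloneqq\int_m^{m'}e^{-s|y|}\diff s\,.
\]
The corresponding bilinear forms are denoted by $\Ds$ and $\Dl$. Both kernels are non-negative. Since $e^{-s|y|}$ is a function of positive type, we have $\Dl(\sigma,\sigma)\ge0$ for every finite signed measure $\sigma$.

\begin{lemma}\label{lem:kernels}
We have
\begin{gather}
\ws(y)\le CK(y)\quad\text{for }|y|\ge L/16\,,\label{eq:k1}\\
\wl(y)\le\frac{e^{-m|y|}}{\max(L,|y|)}\qquad\text{and}\qquad L\,|\nabla\wl(y)|\le CK(y)\,,\label{eq:k2}\\
\big(\sqrt{g(y)}-\sqrt{g(y')}\big)^2\,\wl(y-y')\le C\,g(y)\,K(y-y')\,.\label{eq:k3}
\end{gather}
If $\varrho$ is a probability measure on $B(x,\Rat)$, then
\begin{equation}\label{eq:k4}
|w*(\varrho-\delta_x)(y)|\le CK(y-x)\quad\text{for }|y-x|\ge L/8\,.
\end{equation}
\end{lemma}
\begin{proof}
Write $r=|y|$. Estimate~\eqref{eq:k1} follows from $\ws\le e^{-r/L}/r$. The first bound in~\eqref{eq:k2} is immediate, and the second one follows from
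\[
|\nabla\wl|\le e^{-mr/2}\int_0^{1/L}s\,e^{-sr/2}\diff s\le\frac{Ce^{-mr/2}}{(L+r)^2}\,.
\]
Estimate~\eqref{eq:k3} is trivial for $R=\infty$. Otherwise, let $r=|y-y'|$. By~\eqref{eq:g} and~\eqref{eq:k2}, its left side is at most
\[
C\,g(y)\,\frac{L^2r^2}{R^4}\,e^{r/(4R)}\,\frac{e^{-r/R}}{L+r}=C\,g(y)\,K(y-y')\,\frac{Lr^2(L+r)}{R^4}\,e^{-r/(4R)}\,,
\]
and the last factors are bounded because $L\le R$. Finally, \eqref{eq:k4} follows from the mean value theorem, from $|\nabla w|\le Ce^{-mr/2}r^{-2}$ and from $m\le m_0$.
\end{proof}

\subsection{Repairing a defect}
Let $u_1,u_2$ be the trial states of Lemma~\ref{lem:atom}. For a given nucleus $x$, we denote by $\varrho_n$ the one-body density of $u_n$ translated to $x$, and we put $\varrho_0=0$.

\begin{lemma}[Replacement of an atom]\label{lem:replace}
Let $x\in X$, $S\subset\{1,\dots,N\}$ and $n\in\{0,1,2\}$. Let $\psi\in H^1$ be antisymmetric in the variables outside $S$. Assume that $\psi$ vanishes unless $|y_i-x|\le L/4$ for $i\in S$ and $|y_j-x|\ge L/8$ for $j\notin S$. Then
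\[
\big\langle\psi,\big(H_N-E(N-|S|+n)\big)\psi\big\rangle\ge\Big\langle\psi,\Big(H^{\mathrm{at}}_{x,S}-e_n-\frac\eta8+D\big(\nu_{x,S}-(\varrho_n-\delta_x),\,\nu-\nu_{x,S}\big)\Big)\psi\Big\rangle\,.
\]
\end{lemma}
\begin{proof}
Let $H^{\mathrm{out}}$ be the Hamiltonian of the electrons outside $S$ with the nuclei $X\setminus\{x\}$. On the support of $\psi$ the pseudo-potentials do not couple the two subsystems, so that
\[
H_N=H^{\mathrm{at}}_{x,S}+H^{\mathrm{out}}+D(\nu_{x,S},\nu-\nu_{x,S})\,.
\]
Freeze the variables in $S$, and let $\psi'$ be the resulting function of the other variables. Antisymmetrize the tensor product of $\psi'$ with $u_n$ translated to $x$. The terms of the antisymmetrization have disjoint supports and the Hamiltonian is local. After normalization, the energy is therefore that of the tensor product. The variational principle yields
\[
E(N-|S|+n)\,\|\psi'\|^2\le\Big\langle\psi',\Big(H^{\mathrm{out}}+e_n+\frac\eta8+D(\varrho_n-\delta_x,\nu-\nu_{x,S})\Big)\psi'\Big\rangle\,.
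\]
It remains to integrate over the frozen variables and to subtract.
\end{proof}

We now define the random choice of a defect. For $x\in X$, let
\[
t_x(y)\coloneqq\min\Big(1,\Big(\frac{8|y-x|}L-1\Big)_+\Big)\,,\qquad\vartheta_x\coloneqq\frac\pi2\,t_x^{\,p}\,,\qquad\vartheta\coloneqq\min_{x\in X}\vartheta_x\,.
\]
Thus $\vartheta_x=0$ on $B(x,L/8)$, $\vartheta_x=\pi/2$ outside $B(x,L/4)$, and $\sin^2\vartheta+\sum_x\cos^2\vartheta_x=1$. We set
\[
P_{x,S}(\by)\coloneqq\prod_{i\in S}\cos^2\vartheta_x(y_i)\prod_{j\notin S}\sin^2\vartheta_x(y_j)\,,
\]
which satisfies $\sum_SP_{x,S}=1$. A \emph{defect} $\alpha$ is an object of one of the following two types. It has a probability $P_\alpha$, a charge $\nu_\alpha$, a weight $g_\alpha$ and a size $c_\alpha\ge1$.
\begin{itemize}[noitemsep]
\item An \emph{ion} is a pair $\alpha=(x,S)$ with $|S|\ne1$. Then $P_\alpha=P_{x,S}$, $\nu_\alpha=\nu_{x,S}$, $g_\alpha=g(x)$ and $c_\alpha=\big||S|-1\big|$.
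\item A \emph{free electron} is an index $\alpha=i$. Then $P_\alpha=\sin^2\vartheta(y_i)$, $\nu_\alpha=\delta_{y_i}$, $g_\alpha=g(y_i)$ and $c_\alpha=1$.
\end{itemize}
The functions $G_\alpha\coloneqq\sqrt{g_\alpha P_\alpha}$ are bounded and Lipschitz. We introduce the symmetric functions
\[
\boxed{Z\coloneqq\sum_\alpha g_\alpha P_\alpha\ \le\ Y\coloneqq\sum_\alpha c_\alpha\,g_\alpha P_\alpha\,.}
\]
The total charge decomposes exactly as
\begin{equation}\label{eq:decomp}
\nu=\ndef+\ndip\,,\qquad\ndef\coloneqq\sum_\alpha P_\alpha\nu_\alpha\,,\qquad\ndip\coloneqq\sum_{x\in X}\sum_{i}P_{x,\{i\}}\,(\delta_{y_i}-\delta_x)\,.
\end{equation}
We write $|\ndef|$ and $|\ndip|$ for the same sums with all Dirac masses counted positively, so that $|\nu|=|\ndef|+|\ndip|$. The total mass of a defect is at most $3c_\alpha$, and $g=g_\alpha$ on its support when $P_\alpha\neq0$. Hence
\begin{equation}\label{eq:massdef}
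\sum_\alpha g_\alpha P_\alpha\nu_\alpha=g\,\ndef\qquad\text{and}\qquad\int g\diff|\ndef|\le3Y\,.
\end{equation}
The measure $\ndip$ consists, near each nucleus, of dipoles of length at most $L/4$ and of total weight at most one. By~\eqref{eq:k2}, we obtain
\begin{equation}\label{eq:dip}
\|\wl*\ndip\|_\infty+\big\|K*|\ndip|\big\|_\infty\le C\Lambda\,.
\end{equation}

\begin{prop}\label{prop:repair}
For $\epsilon$ small enough and every antisymmetric $\phi\in H^1$, we have
\begin{equation}\label{eq:gain}
\sum_\alpha\langle G_\alpha\phi,\cH G_\alpha\phi\rangle\ge\frac\eta4\int Y|\phi|^2\,.
\end{equation}
Moreover, almost everywhere,
\begin{equation}\label{eq:grad}
\sum_\alpha|\nabla G_\alpha|^2+\sum_{x\in X}\sum_ig(x)\Big|\nabla\sqrt{P_{x,\{i\}}}\Big|^2\le C\epsilon^2\,(Y+1)\,.
\end{equation}
\end{prop}
\begin{proof}
We proceed in three steps.

\paragraph{First step.} We claim that $\psi=G_\alpha\phi$ satisfies
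\begin{equation}\label{eq:one}
\langle\psi,\cH\psi\rangle\ge\int\Big[\Big(\frac{3\eta}8-C\Lambda\Big)c_\alpha+\Dl(\nu_\alpha,\nu)-C\,W_\alpha\Big]|\psi|^2\,,
\end{equation}
where $W_\alpha=(K*|\nu|)(x)$ for an ion $\alpha=(x,S)$ and $W_\alpha=0$ for a free electron. In both cases we use the identity
\begin{equation}\label{eq:split}
D(\nu_\alpha,\nu-\nu_\alpha)=\Ds(\nu_\alpha,\nu-\nu_\alpha)+\Dl(\nu_\alpha,\nu)-\Dl(\nu_\alpha,\nu_\alpha)\,.
\end{equation}

Let $\alpha=i$. Then $\psi$ is antisymmetric in the other $N-1$ variables, and $\dist(y_i,X)\ge L/8$ on its support. We drop $-\Delta_{y_i}$ and use $H_{N-1}\ge\cE+\mu(N-1)$. This bounds $\cH$ from below by $-\mu+D(\nu_\alpha,\nu-\nu_\alpha)$ in the state $\psi$. The first term in~\eqref{eq:split} is at least $-C\Lambda$ by~\eqref{eq:k1}, and the last one is at least $-1/L$. Since $-\mu\ge\eta$, we get~\eqref{eq:one}.

Let $\alpha=(x,S)$ and $n=|S|$. We apply Lemma~\ref{lem:replace}, inserting one electron, together with $E(N-n+1)\ge\cE+\mu(N-n+1)$. In the state $\psi$, we find that $\cH$ is bounded from below by
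\[
H^{\mathrm{at}}_{x,S}-e_1-\mu(n-1)-\frac\eta8+D(\nu_\alpha,\nu-\nu_\alpha)-D(\varrho_1-\delta_x,\nu-\nu_\alpha)\,.
\]
The last term is at least $-CW_\alpha$ by~\eqref{eq:k4}. In $\Ds(\nu_\alpha,\nu-\nu_\alpha)$ we keep only the attractive terms. They involve distances at least $L/8$, so that
\[
\Ds(\nu_\alpha,\nu-\nu_\alpha)\ge-C\Lambda n-CW_\alpha
\]
by~\eqref{eq:k1}. Next, we have
\[
\Dl(\nu_\alpha,\nu_\alpha)\le\Sigma+\frac{n+1}L\qquad\text{with}\qquad\Sigma\coloneqq2\sum_{i<j\in S}\wl(y_i-y_j)\,.
\]
Recall that $n+1\le3c_\alpha$ and $1/L\le\Lambda$. It is thus enough to check that, in the state $\psi$,
\begin{equation}\label{eq:ion}
H^{\mathrm{at}}_{x,S}-\Sigma-e_1-\mu(n-1)\ge\Big(\frac\eta2-\frac CL\Big)c_\alpha\,.
\end{equation}
The function $\psi$ is antisymmetric in the variables in $S$. Let $n_*$ be given by Lemma~\ref{lem:atom}. If $n\le n_*$, then~\eqref{eq:ion} follows from $H^{\mathrm{at}}_{x,S}\ge e_n$, from~\eqref{eq:mu} and from $\Sigma\le n_*^2/L$. If $n>n_*$, we notice that $2\wl(y)\le w(y)$ for $|y|\le L/2$ by~\eqref{eq:k2}. The repulsion in $H^{\mathrm{at}}_{x,S}$ therefore dominates $\Sigma$. The one-body part is at least $-\eta(n-1)/2$ by Lemma~\ref{lem:atom}, and~\eqref{eq:ion} follows from $-e_1>0$ and $-\mu\ge\eta$.

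\paragraph{Second step.} We sum~\eqref{eq:one} over $\alpha$, with $|\psi|^2=g_\alpha P_\alpha|\phi|^2$. By~\eqref{eq:g} we have $\sum_xg(x)K(x-y)\le\Lambda g(y)$. Using also $\sum_SP_{x,S}=1$, \eqref{eq:massdef} and~\eqref{eq:dip}, we obtain
\[
\sum_\alpha g_\alpha P_\alpha W_\alpha\le C\Lambda Z+\sum_{x\in X}g(x)\,\big(K*|\ndef|\big)(x)\le C\Lambda Y\,.
\]
The long range terms are not small individually, but their sum is
\[
\sum_\alpha g_\alpha P_\alpha\Dl(\nu_\alpha,\nu)=\Dl(g\ndef,\ndef)+\Dl(g\ndef,\ndip)\,.
\]
The second term on the right is at least $-C\Lambda Y$ by~\eqref{eq:massdef} and~\eqref{eq:dip}. For the first one, we write
\[
\Dl(g\ndef,\ndef)=\Dl\big(\sqrt g\,\ndef,\sqrt g\,\ndef\big)+\frac12\iint\big(\sqrt{g(y)}-\sqrt{g(y')}\big)^2\wl(y-y')\diff\ndef(y)\diff\ndef(y')\,.
\]
The first term is non-negative. In the double integral, only pairs made of an electron and a nucleus contribute negatively, and each nucleus has weight at most one in $\ndef$. By~\eqref{eq:k3}, this integral is at least
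\[
-C\int g(y)\sum_{x\in X}K(y-x)\diff|\ndef|(y)\ge-C\Lambda Y\,.
\]
Altogether, the left side of~\eqref{eq:gain} is at least $(3\eta/8-C\Lambda)\int Y|\phi|^2$. We conclude with Lemma~\ref{lem:small}.

\paragraph{Third step.} We prove~\eqref{eq:grad}. For each $x$ we have $\sum_S|\nabla\sqrt{P_{x,S}}|^2=\sum_i|\nabla\vartheta_x(y_i)|^2$. Since $|\nabla\log g|\le1/L$, the left side of~\eqref{eq:grad} is at most
\[
C\sum_ig(y_i)\,|\nabla\vartheta(y_i)|^2+CL^{-2}Z\,.
\]
The gradient of $\vartheta$ is supported in the balls $B(x,L/4)$, where $|\nabla\vartheta|^2\le Cp^2L^{-2}t_x^{2p-2}$. If $t_x\ge1/e$, then $t_x^{2p-2}\le e^2t_x^{2p}\le e^2\sin^2\vartheta$. If $t_x<1/e$, then $\cos^2\vartheta\ge1/2$, hence $t_x^{2p-2}\le2e^{2-2p}\cos^2\vartheta$. Now $\sum_ig(y_i)\sin^2\vartheta(y_i)\le Y$ and
\[
\sum_ig(y_i)\cos^2\vartheta(y_i)=\sum_{x\in X}g(x)\sum_S|S|\,P_{x,S}\le\sum_{x\in X}g(x)+Y\,.
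\]
By our choice of $p$, we have $e^{2-2p}\sum_xg(x)\le1$. The left side of~\eqref{eq:grad} is thus at most $Cp^2L^{-2}(Y+1)$, and we use Lemma~\ref{lem:small} again.
\end{proof}

\subsection{Cost of a charged cell}
For $z\in\Z^d$, we denote by $\cU_0(z)$ the set $\{Z\ge1/8\}$, where $Z$ is built with the center $y_*=Lz$.

\begin{prop}\label{prop:defect}
For $\epsilon$ small enough, the set $\cU_0(z)$ costs at least $\eta/8$. It contains every configuration $\by$ for which there exists $\by'$ such that $\max_i|y'_i-y_i|<L/12$ and $q[\by'](z)\ne0$.
\end{prop}
\begin{proof}
Let $\phi$ be antisymmetric and vanish outside $\cU_0(z)$. We apply Lemma~\ref{lem:IMS} to the family $(G_\alpha)$, and Proposition~\ref{prop:repair} to the antisymmetric function $\tilde\phi$. Since $Y\ge Z\ge1/8$ on $\cU_0(z)$, we get
\[
\langle\phi,\cH\phi\rangle\ge\int\frac{\eta Y/4-C\epsilon^2(Y+1)}{Z}\,|\phi|^2\ge\frac\eta8\,\|\phi\|^2\,.
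\]

Now let $\by$ and $\by'$ be as in the statement. If $y_i\in B(x,L/4)$, then $\Pi(y_i')=x$, so that $y_i'$ and $x$ lie in the same cell. As $q[\by'](z)\ne0$, one of the following must occur:
\begin{enumerate}[noitemsep,label=(\alph*)]
\item some $i$ satisfies $y_i'\in Q_z$ and $\dist(y_i,X)\ge L/4$;
\item for some nucleus $x\in Q_z$, the ball $B(x,L/4)$ contains no point of $\by$;
\item for some nucleus $x\in Q_z$, this ball contains two points $y_i$ and $y_j$.
\end{enumerate}
In case (a) we have $P_i=1$, and in case (b) we have $P_{x,\emptyset}=1$. In case (c), either $\max(P_i,P_j)\ge1/2$, or else $\sum_{S\supset\{i,j\}}P_{x,S}\ge1/4$. All the points $y$ involved satisfy $|\Pi(y)-Lz|\le3L$, hence $g(y)\ge1/2$. Therefore $Z(\by)\ge1/8$.
\end{proof}

\subsection{Erasing neutral clusters}\label{sec:clusters}
In this section, $q:\Z^d\to\Z$ is a finitely supported function, and $\Z^d$ is endowed with the norm $|\cdot|_\infty$. We say that $q$ is \emph{neutral} if $\sum_zq(z)=0$. The \emph{$\rho$-clusters} of $q$ are the connected components of $\supp q$, two points being adjacent when their distance is at most $\rho$.

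We denote by $T_{\rho,\lambda}q$ the function obtained by setting $q$ to zero on each $\rho$-cluster of total charge zero and of diameter at most $\lambda$. This map preserves the total charge and does not enlarge the support. The value $(T_{\rho,\lambda}q)(z)$ depends only on the restriction of $q$ to the box of radius $\rho+\lambda$ around $z$.

\begin{lemma}\label{lem:erase}
Let $\xi$ be a sum of at most $n$ neutral functions, each with a support of diameter at most $s$. Then $T_{ns,\,n^2s}\,\xi=0$.
\end{lemma}
\begin{proof}
Group the terms into classes, by connecting two terms whose supports intersect. Different classes have disjoint supports. The sum over a class with $n'$ terms is neutral, and its support has diameter at most $n's\le ns$. This support thus lies in a single $ns$-cluster of $\xi$. Each cluster is a union of such supports. It has total charge zero, and its diameter is at most $ns+(n-1)ns=n^2s$.
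\end{proof}

We define the tolerances $\tau_k\coloneqq2^{-k}/24$ for $k\ge0$, and the margins $b_0\coloneqq1/24$ and $b_k\coloneqq2^{2^k}$ for $k\ge1$. Starting from $\cT_0=\mathrm{id}$ and $r_0=0$, we set recursively
\begin{gather*}
n_k\coloneqq\Big(\frac{b_{k+1}}{\tau_{k+1}}\Big)^2,\qquad s_k\coloneqq2r_k+b_{k+1}+2\,,\qquad\ell_k\coloneqq(n_k+n_k^2)\,s_k\,,\\
\boxed{\cT_{k+1}\coloneqq T_{n_ks_k,\,n_k^2s_k}\circ\cT_k\,,\qquad r_{k+1}\coloneqq r_k+\ell_k\,.}
\end{gather*}
These sequences are universal. We have $\ell_k\to\infty$. From $\log n_k\le C2^k$ and $r_{k+1}+1\le Cn_k^3(r_k+1)$, we also get
\begin{equation}\label{eq:growth}
\log\ell_k\le\log r_{k+1}\le C2^k\,.
\end{equation}
The map $\cT_k$ preserves the total charge and does not enlarge the support, and $(\cT_kq)(z)$ depends only on $q$ within distance $r_k$ of $z$. In particular, suppose that we move one unit of charge from $z$ to $z'$. Then $\cT_kq$ changes by a neutral function, whose support has diameter at most $|z-z'|_\infty+2r_k$.

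We now come back to the electrons. For $k\ge0$ and $z\in\Z^d$, we introduce the open symmetric sets
\begin{gather*}
\cB_k(z)\coloneqq\Big\{\by\ \Big|\ \text{there exists }\by'\text{ with }\max_i|y_i'-y_i|<\tau_kL\text{ and }\big(\cT_kq[\by']\big)(z)\ne0\Big\}\,,\\
\cU_{k+1}(z)\coloneqq\bigcup_{|z'-z|_\infty\le\ell_k}\cB_k(z')\,.
\end{gather*}

\begin{prop}[Surviving charges have a large margin]\label{prop:margin}
For all $k\ge0$ and $z\in\Z^d$, we have
\[
\dist\big(\cB_k(z),\,\cU_k(z)^c\big)\ge b_kL\,.
\]
\end{prop}
\begin{proof}
For $k=0$, this is the second part of Proposition~\ref{prop:defect}, since $\tau_0+b_0=1/12$. To treat the index $k+1$, assume by contradiction that $\by\in\cB_{k+1}(z)$, $\tilde\by\notin\cU_{k+1}(z)$ and $|\by-\tilde\by|<b_{k+1}L$. Choose $\by'$ such that $\max_i|y'_i-y_i|<\tau_{k+1}L$ and $(\cT_{k+1}q[\by'])(z)\ne0$.

The set $J=\{i\mid|y_i-\tilde y_i|>\tau_{k+1}L\}$ has at most $n_k$ elements. Define $\by''$ by $y''_i=\tilde y_i$ for $i\in J$, and $y_i''=y_i'$ for $i\notin J$. Then $\max_i|y''_i-\tilde y_i|<2\tau_{k+1}L=\tau_kL$. Since $\tilde\by\notin\cU_{k+1}(z)$, the function $\cT_kq[\by'']$ vanishes on the box of radius $\ell_k$ around $z$.

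We pass from $\by''$ to $\by'$ by moving the electrons of $J$ one at a time. Each of them moves by less than $(b_{k+1}+\tau_{k+1})L$, so the index of its cell changes by at most $b_{k+1}+2$. Consequently,
\[
\xi\coloneqq\cT_kq[\by']-\cT_kq[\by'']
\]
is a sum of at most $n_k$ neutral functions with supports of diameter at most $s_k$. On the box of radius $\ell_k$ around $z$, we have $\cT_kq[\by']=\xi$. By locality and Lemma~\ref{lem:erase},
\[
\big(\cT_{k+1}q[\by']\big)(z)=\big(T_{n_ks_k,\,n_k^2s_k}\,\xi\big)(z)=0\,,
\]
which is a contradiction.
\end{proof}

\begin{cor}\label{cor:cost}
For $\epsilon$ small enough, all the sets $\cU_k(z)$ cost at least $\eta/16$, for every $N\geq 0$.
\end{cor}
\begin{proof}
The sets $\cU_0(z)$ cost at least $\eta/8$ by Proposition~\ref{prop:defect}. Suppose that the sets $\cU_k(z')$ cost at least $c$ for all $z'$. By Lemma~\ref{lem:union} and Proposition~\ref{prop:margin}, the sets $\cU_{k+1}(z)$ cost at least
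\[
c-3\,(b_kL)^{-2}\big(1+d\log(2\ell_k+1)\big)^2\,.
\]
By~\eqref{eq:growth}, the sum of all the losses is at most $CL^{-2}\sum_k4^kb_k^{-2}\le C\epsilon^2$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of the lower bound~\eqref{eq:lower}]
Let $N\ne M$ and let $\phi\in H^1$ be antisymmetric with compact support. For $k$ large enough, $q[\by]$ is supported in the box of radius $\ell_k$ around the origin for all $\by\in\supp\phi$. The function $\cT_kq[\by]$ is supported in the same box. It is not zero, because its total charge is $N-M$. Hence $\supp\phi\subset\cU_{k+1}(0)$, and Corollary~\ref{cor:cost} gives $\langle\phi,\cH\phi\rangle\ge\eta\|\phi\|^2/16$. By density, we have shown that
\[
\boxed{E(N)-\mu N\ge\cE+\frac\eta{16}\qquad\text{for all }N\ne M\,.}
\]
The infimum defining $\cE$ is therefore attained at $N=M$, that is,
\begin{equation}\label{eq:neutral}
\cE=E(M)-\mu M\,.
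\end{equation}
We obtain~\eqref{eq:lower} by choosing $\mu=-I+\eta$ and $\mu=-A-\eta$.
\end{proof}

\begin{proof}[Proof of the upper bounds~\eqref{eq:upper}]
Let $\Psi$ be a normalized ground state of $H_M$, and write $\mathbb E[F]=\int F|\Psi|^2$. By~\eqref{eq:neutral} we have $\cH\Psi=0$. As $\cH$ commutes with permutations, every real bounded Lipschitz function $G$, symmetric or not, satisfies
\begin{equation}\label{eq:gs}
\langle G\Psi,\cH G\Psi\rangle=\mathbb E\big[|\nabla G|^2\big]\,.
\end{equation}
Fix a nucleus $x$ and take $y_*=x$, so that $g(x)=1$. Proposition~\ref{prop:repair} gives $\eta\,\mathbb E[Y]/4\le C\epsilon^2(\mathbb E[Y]+1)$, whence $\mathbb E[Y]\le C\epsilon^2$. By~\eqref{eq:grad} and~\eqref{eq:gs}, the functions $\Psi_i=\sqrt{P_{x,\{i\}}}\,\Psi$ then satisfy
\[
\sum_i\|\Psi_i\|^2\ge1-\mathbb E[Y]\ge\frac12\qquad\text{and}\qquad\sum_i\big\langle\Psi_i,(H_M-E(M))\Psi_i\big\rangle\le C\epsilon^2\,.
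\]
Let $n\in\{0,2\}$. Lemma~\ref{lem:replace} with $S=\{i\}$, together with $H^{\mathrm{at}}_{x,S}\ge e_1$, yields
\[
E(M-1+n)\,\|\Psi_i\|^2\le\Big\langle\Psi_i,\Big(H_M+e_n-e_1+\frac\eta8+D\big(\varrho_n-\delta_{y_i},\nu-\nu_{x,\{i\}}\big)\Big)\Psi_i\Big\rangle\,.
\]
We estimate the last term on the support of $\Psi_i$. In its short range part, the interaction of $y_i$ with the other electrons comes with a negative sign, and all other distances are at least $L/16$. By~\eqref{eq:k1} and~\eqref{eq:k2}, this term is at most
\[
C\Lambda+C\big(K*|\nu|\big)(x)+3\sup_{B(x,L/4)}|\wl*\nu|\,.
\]
For $y\in B(x,L/4)$, we have $K(y-y')+\wl(y-y')\le CL^{-1}g(y')$ by~\eqref{eq:g} and~\eqref{eq:k2}. In view of~\e\eqref{eq:decomp}--\eqref{eq:dip}, the quantity above is thus at most $C\Lambda+CY/L\le C\epsilon(1+Y)$. We sum over $i$ and use $\sum_iP_{x,\{i\}}\le1$. This gives
\[
E(M-1+n)-E(M)\le e_n-e_1+\frac\eta8+C\epsilon\,,
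\]
which implies~\eqref{eq:upper}. The proof of Theorem~\ref{theo:gap} is complete.
\end{proof}

\section{Proof of Theorem~\ref{theo:decay}}\label{sec:proof2}

We fix $\eta=\frac14\inf_m(I-A)$ and keep the notation of Section~\ref{sec:proof1}, with $N=M$.

\paragraph{First step.} We show that surviving charges are rare in a ground state, by Agmon's method \cite{Agmon}. Let $\beta=\sqrt\eta/8$ and
\[
F\coloneqq\exp\Big(\beta\min\big(\dist(\cdot,\cU_k(z)^c),\,b_kL\big)\Big)-1\,.
\]
This function is symmetric, vanishes outside $\cU_k(z)$ and satisfies $|\nabla F|\le\beta(F+1)$. Corollary~\ref{cor:cost} and~\eqref{eq:gs} give
\[
\frac\eta{16}\,\|F\Psi\|^2\le\beta^2\,\|(F+1)\Psi\|^2\,.
\]
Hence $2\|F\Psi\|\le\|F\Psi\|+1$, that is, $\|F\Psi\|\le1$. By Proposition~\ref{prop:margin}, we deduce that
\begin{equation}\label{eq:rare}
\|\one_{\cB_k(z)}\Psi\|\le\big(e^{\beta b_kL}-1\big)^{-1}\le2e^{-\beta b_kL}
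\end{equation}
for all $k$ and $z$, provided that $\epsilon$ is small.

\paragraph{Second step.} We show that moving an electron far away creates a surviving charge. Let $z\ne z'$ in $\Z^d$ and let $k$ be the largest integer such that $2r_k<|z-z'|_\infty$. Denote by $\Omega\subset\Z^d$ the box of radius $r_k$ around $z$, and put $\cB=\bigcup_{u\in\Omega}\cB_k(u)$.

Let $\by^0$ be a configuration of $M-1$ electrons, let $y\in Q_z$ and let $y'\in Q_{z'}$. We claim that $(y,\by^0)$ or $(y',\by^0)$ belongs to $\cB$. Their cell charges are $q^0+\one_{\{z\}}$ and $q^0+\one_{\{z'\}}$, where $q^0=q[\by^0]$. By locality, $\cT_k(q^0+\one_{\{z'\}})$ coincides with $\cT_kq^0$ on $\Omega$. On the other hand, $\cT_k(q^0+\one_{\{z\}})-\cT_kq^0$ is supported in $\Omega$ and has total charge one. The functions $\cT_k(q^0+\one_{\{z\}})$ and $\cT_k(q^0+\one_{\{z'\}})$ thus cannot both vanish on $\Omega$, which proves the claim.

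\paragraph{Third step.} Let $f$ and $f'$ be normalized and supported in $Q_z$ and $Q_{z'}$ respectively. The function $\Psi'=\one_{\cB^c}\Psi$ is antisymmetric. By the second step, $a(f)\Psi'$ and $a(f')\Psi'$ are orthogonal. Since $\|a(f)\|=\|a(f')\|=1$, estimate~\eqref{eq:rare} gives
\[
|\langle a(f)\Psi,a(f')\Psi\rangle|\le2\,\|\one_\cB\Psi\|\le4\,(2r_k+1)^{d/2}e^{-\beta b_kL}\,.
\]
We have $2r_k+1\le|z-z'|_\infty\le2r_{k+1}$. By~\eqref{eq:growth}, there are $c,\kappa>0$ such that $b_k\ge c\,|z-z'|_\infty^\kappa$. After decreasing $c$ to absorb the polynomial factor, we obtain
\[
\|\one_{Q_{z'}}\gamma_\Psi\one_{Q_z}\|\le C\exp\big(-cL\,|z-z'|_\infty^\kappa\big)\,.
\]
Each of the balls $B$ and $B'$ meets a bounded number of cells, and the corresponding indices satisfy $|z-z'|_\infty\ge r/(4L)$. This proves Theorem~\ref{theo:decay}.\qed

\appendix
\section{The isolated atom}\label{sec:atom}

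\begin{lemma}\label{lem:atom}
We have $A\ge0$ and $\inf_{0\le m\le m_0}(I-A)>0$. Moreover, for every $\eta>0$ there exist $n_*\ge2$ and $\Rat>0$, with $\supp\Vpp\subset B(0,\Rat)$, such that the following holds for all $m\in[0,m_0]$.
\begin{enumerate}[noitemsep,label=(\roman*)]
\item For $n>n_*$, we have $\sum_{i=1}^n(h_m)_i\ge-\eta(n-1)/2$ on $\bigwedge^nL^2(\R^d,\C^2)$.
\item For $n\in\{1,2\}$, there is a smooth normalized antisymmetric function $u_n$, compactly supported in $B(0,\Rat)^n$, whose energy is at most $e_n+\eta/8$.
\end{enumerate}
\end{lemma}
\begin{proof}
Spreading the electrons shows that $e_n\le0$. Thus $A\ge-I/(n-1)$ for all $n\ge2$, and $A\ge0$.

We have $0\le w_m-w_{m'}\le m'-m$ for $m\le m'$. Hence each $e_n$ is continuous in $m$, and $h_0\le h_m\le h_0+m$. In particular $I\ge m_0>0$, so $-I$ is an isolated eigenvalue of $h_m$ on $L^2(\R^d)$. It is simple \cite[Section XIII.12]{RS4}, and we call $v$ the corresponding eigenfunction. Let $-I'\in(-I,0]$ be the second min-max level of $h_m$. The Pauli principle and $w_m\ge0$ give $e_n\ge-2I-(n-2)I'$ for $n\ge2$. Therefore
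\[
A\le\max\Big(A_1,\frac{I+I'}2\Big)\,.
\]
We also have $A_1<I$, that is, $e_2>-2I$. Otherwise, a minimizing sequence for $e_2$ would converge in $L^2$, up to a subsequence, to $v\otimes v$ times a spin state, while its repulsion energy would tend to zero. This contradicts Fatou's lemma, since $w_m>0$. The above maximum is thus smaller than $I$. It is continuous in $m$, as is $I$, and the uniform bound on $I-A$ follows by compactness.

For (i), the Pauli principle and $h_m\ge h_0$ give
\[
\sum_{i=1}^n(h_m)_i\ge-\frac{\eta n}4-2\tr\Big(h_0+\frac\eta4\Big)_-\,,
\]
where the trace is finite because $\sigma_{\mathrm{ess}}(h_0)=[0,\infty)$. For (ii), smooth compactly supported functions are dense in $H^1$, and the energy is Lipschitz in $m$ uniformly in the state. Finitely many trial functions thus suffice to cover $[0,m_0]$.
\end{proof}

\end{document}
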